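\documentclass[a4paper,leqno,11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\theoremstyle{definition}
\newtheorem{rmks}[subsection]{Remarks}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sI}{\mathcal I}
\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\Kb}{\overline K}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Zeros of difference equations]{A Skolem--Mahler--Lech theorem for\\
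difference equations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Derksen, the zeros of a linear recurrence sequence with constant
coefficients in a field of characteristic $p$ form, up to a finite set, a finite union of
arithmetic progressions and $p$-sets. We prove the same statement for all $q$-holonomic
sequences. We also prove it for recurrences whose coefficients are rational functions
evaluated along an orbit of a polynomial, provided that its degree is not one of
$p,p^2,\ldots$ This establishes the dynamical Mordell--Lang conjecture of Ghioca and
Scanlon for skew-linear maps over such a polynomial, or over any automorphism of $\PP^1$,
in every dimension and for every subvariety.
\end{abstract}

\maketitle
\thispagestyle{empty}
\setcounter{tocdepth}{1}\tableofcontents

\section*{Introduction}

Let $\Omega$ be a field of characteristic $p>0$. The Skolem--Mahler--Lech theorem fails
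for linear recurrence sequences in $\Omega$: if $t$ is transcendental, then
$(1+t)^n-t^n-1$ vanishes exactly when $n$ is a power of $p$. Call \textit{$p$-set} the set
of non-negative numbers of the form
\[ c_0+c_1Q^{m_1}+\cdots+c_lQ^{m_l},\qquad m_1,\ldots,m_l\in\NN, \]
where $l\geq0$, $Q>1$ is a power of $p$, and the $c_i\in\QQ$ are such that all these
numbers are integers. A subset of $\NN$ is \textit{$p$-normal} if it differs by a finite
set from a finite union of arithmetic progressions and $p$-sets. Derksen \cite{De} proved
that the zero set of a linear recurrence sequence with constant coefficients is
$p$-normal. Dong and Shafrir have extended his theorem to rings of positive characteristic
(see \cite{DS}).

Here we allow the coefficients to vary. Let $g\in\Omega(x)$, let $x_n=g^n(x_0)$ be an
infinite orbit of $g$, and consider a non-trivial recurrence
\[ A_0(x_n)a_n+A_1(x_n)a_{n+1}+\cdots+A_r(x_n)a_{n+r}=0,\qquad A_i\in\Omega(x). \]
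For $g(x)=qx$, its solutions are the $q$-holonomic sequences. We prove in Theorem
\ref{Main} that \textit{the zero set of any solution is $p$-normal if $g$ is an
automorphism of $\PP^1$, or a polynomial of degree $d\geq2$ which is not a power of $p$}.
Nothing is assumed on $\Omega$, on the order of the recurrence, or on its singularities.
For the corresponding problem in characteristic $0$, see \cite{Wi}, \cite{Ga} and
\cite{GX}.

This is a case of the dynamical Mordell--Lang problem. Ghioca and Scanlon conjectured
that, in characteristic $p$, the times at which an orbit of a self-map of a variety meets
a subvariety form a finite union of progressions and $p$-sets \cite[Conj.~1.1]{Gh}.
Self-maps of semiabelian varieties are studied in \cite{Gh}, \cite{CGSZ} and \cite{GOSS},
by means of the Mordell--Lang theorem of Moosa and Scanlon \cite{MS}. Xie and Yang
\cite{XY1} showed that the conjecture is false in general, and described the return sets
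of maps whose iterates have bounded degree. The problem is now to find the classes of maps
for which it holds; see \cite{XY2} and \cite{Ly} for recent work. Theorem \ref{DML} proves
it for the skew-linear maps $(x,y)\mapsto(g(x),A(x)y+h(x))$ of $\PP^1\times\Af^N$, with
$g$ as above. Such maps were studied in characteristic $0$ by Ghioca and Xie \cite{GX}.
Their iterates have in general unbounded degree. As far as we know, the only earlier
result which applies to all of them in characteristic $p$ says that a return set is the
union of finitely many progressions and of a set of density zero \cite{BGT}. We do not
settle the case where $g$ is an arbitrary rational function, or a polynomial of degree
$p^e$ with $e\geq1$.

The proof has three parts. First, we embed the data in a local field in which the orbit of
$x_0$ tends to an attracting fixed point, and we write the solutions as sums of
exponentials multiplied by sequences with regular asymptotic behaviour (Theorem
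\ref{Structure}). This follows the classical local theory of $q$-difference and Mahler
equations \cite{Ad}, \cite{Sa}, \cite{RSZ}, \cite{Ro}; Garoufalidis \cite{Ga} used such
expansions for $q$-holonomic sequences in characteristic $0$. The series which occur may
diverge, and the constants may be transcendental over the original field, so that the
Mordell--Lang theorem for tori does not apply.

Second, we follow the zeros along an ultrafilter. An exponential sequence then generates a
module of rank one which descends through every power of Frobenius, hence is stable under
all differential operators of the local field, as in the theorem of Katz
\cite[Th.~1.3]{Gi}. Minimal relations between such sequences must be horizontal. This
forces their coefficients to converge (Proposition \ref{Disjoint}), and allows us to
extract $p$-power roots until the relation breaks up (Theorem \ref{Circuit}). Descent
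through all powers of Frobenius was used for the Mordell--Lang problem by Abramovich and
Voloch \cite{AV}, and our induction on the length of a relation is modelled on Derksen's.
Third, we conclude by compactness. When $d\geq2$, we also use the theorem of Evertse and of
van der Poorten--Schlickewei on sums of $S$-units.

\vspace{2mm}
\noindent\textbf{Conventions.} ---\ \ a) We denote by $k$ a finite field of characteristic
$p$, by $K$ the field $k((t))$, and by $v$ and $|\cdot|$ its valuation and absolute value,
extended to an algebraic closure $\Kb$. A finite extension of $K$ is again of this form.

b) We write $K\{X\}$ for the ring of power series with positive radius of convergence, and
$K(\{X\})\subset K((X))$ for its field of fractions.

c) A subset of $\NN$ is \textit{elementary} if it is an infinite arithmetic progression or
a $p$-set. The powers of $Q$ are eventually periodic modulo any integer. Hence, for
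arbitrary $c_i\in\QQ$, the non-negative integers of the form $c_0+\sum c_iQ^{m_i}$ which
lie in a given residue class form a finite union of $p$-sets.

\section{Difference equations at an attracting point}

This section describes the solutions of a linear difference equation along an orbit which
tends to an attracting fixed point.

\subsection{}\label{Setup}
Let $g\in K\{X\}$ have order $d\geq1$, and let $u=(u_n)$ be a sequence in $K^\times$
tending to $0$, such that $u_{n+1}=g(u_n)$ for large $n$. If $d=1$, we assume that $g=qX$
and $u_n=q^n$, where $0<|q|<1$. Let $\sS$ be the ring of sequences with values in some
finite extension of $K$, two sequences being identified when they agree for large $n$. We
denote by $\sigma$ the shift, $(\sigma a)_n=a_{n+1}$.

For each $e\geq1$, there is a convergent series $\tilde g$ over a finite extension of $K$
such that $\tilde g(X)^e=g(X^e)$: use the binomial series for the part of $e$ prime to
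$p$, and take roots termwise for the $p$-part. Iterating $\tilde g$ on an $e$-th root of
$u_{n_0}$, with $n_0$ large, we obtain a sequence $u^{1/e}\in\sS$ such that $\sigma
u^{1/e}=\tilde g(u^{1/e})$. Doing this successively, we fix a compatible system of powers
$u^c$, $c\in\QQ$. When $d=1$, we take $u^c_n=q^{cn}$ for a compatible system of powers of
$q$. Let $\sO\subset\sS$ be the union of the fields $K'(\{u^{1/e}\})$, for $K'/K$ finite
and $e\geq1$. This is a field stable under $\sigma$, and its $u$-adic valuation satisfies
$\ord(\sigma f)=d\ord f$.

If $d=1$, we set $\theta^c_n=q^{cn(n-1)/2}$ for $c\in\QQ$, so that
$\sigma\theta^c=u^c\theta^c$. If $d\geq2$, we only allow $c=0$, and $\theta^0=1$.

Suppose that $d=1$. A sequence $H\in\sS$ has the \textit{expansion} $\hat H=\sum
h_jX^j\in K'((X^{1/e}))$ if
\[ \Big|H_n-\sum_{j<M}h_jq^{jn}\Big|=O(|q|^{Mn})\qquad\text{for every }M. \]
Expansions are unique, and compatible with sums, products and $\sigma$. Every such series
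is the expansion of a sequence: truncate it at an order which tends slowly enough to
infinity with $n$. We call $H$ \textit{regular} if it has a non-zero expansion.

Suppose that $d\geq2$. We call $H$ \textit{regular} if there are rational numbers
$\gamma=\gamma(H)$ and $\beta$ such that $v(H_n)=\gamma d^n+\beta$ for large $n$. Since
$v(u_{n+1})-dv(u_n)$ is eventually constant, $u$ is regular.

In both cases, the non-zero elements of $\sO$ are regular, and so are products of regular
sequences. By Zorn's lemma, there is a maximal $\sigma$-stable $\sO$-subspace
$\sH\subset\sS$ which contains $\sO$ and whose non-zero elements are all regular. We fix
one, and we denote by $\sE$ the set of finite sums of sequences
\begin{equation}\label{terms}
\binom nj\lambda^n\theta^c_nH_n,\qquad j\in\NN,\quad\lambda\in\Kb^\times,\quad H\in\sH.
\end{equation}

\begin{thm}\label{Structure}
Let $D=f_0+f_1\sigma+\cdots+f_r\sigma^r$, with $f_i\in\sO$ and $f_0f_r\neq0$. Then every
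$a\in\sS$ such that $Da=0$ belongs to $\sE$.
\end{thm}

The proof is given in \ref{PfStructure}. It rests on two lemmas, the first of which goes
back to Adams \cite{Ad} for complex $q$-difference equations.

\begin{lem}\label{Adams}
If $r\geq1$, then $D$ annihilates a sequence $\lambda^n\theta^cf$, with
$\lambda\in\Kb^\times$ and $f\in\sO^\times$.
\end{lem}

\begin{proof}
Let $m$ be the maximum of $(\ord f_0-\ord f_i)/(1+d+\cdots+d^{i-1})$, for $i\geq1$ and
$f_i\neq0$. Set $\vartheta=\theta^m$ if $d=1$, and $\vartheta=u^{m/(d-1)}$ otherwise. Then
$\sigma^i\vartheta/\vartheta$ lies in $\sO$ and has order $m(1+\cdots+d^{i-1})$. Hence
\[ D(\vartheta G)=f_0\vartheta\sum_ib_i\sigma^iG, \]
where $b_0=1$ and $\ord b_i\geq0$, with equality for some $i\geq1$. Enlarging $K$ and
replacing $u$ by a root, we may assume that $b_i\in K\{u\}$. Put $q=g'(0)$, which is $0$
if $d\geq2$.

The polynomial $B(X)=\sum b_i(0)X^i$ is not constant, and $B(0)=1$. Let $\lambda$ be a
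root of smallest absolute value, which we may assume to lie in $K$. Then $B(\lambda
q^j)\neq0$ for $j\geq1$. The operator $D_1=\sum\lambda^ib_i\sigma^i$ maps $1$ into
$uK\{u\}$, and maps $u^j$ to $B(\lambda q^j)u^j$ modulo $u^{j+1}$ for $j\geq1$. So, for
any $M$, there is a polynomial $G_0$ such that $G_0(0)=1$ and $D_1G_0\equiv0\bmod u^M$.

Choose a small closed disc on which the $b_i$ converge and which $g$ maps into a strictly
smaller disc. On the Banach space of multiples of $u^M$ which converge on this disc, the
norm of $\sigma$ tends to $0$ as $M\to\infty$. Thus $D_1$ is invertible on this space for
large $M$, and we can correct $G_0$ to a series $G\in1+uK\{u\}$ such that $D_1G=0$. Then
$D(\lambda^n\vartheta G)=0$.
\end{proof}

\begin{lem}\label{Sum}
Let $H\in\sH$, $\lambda\in\Kb^\times$, and $T=\lambda u^c\sigma-1$. There exist
$H'\in\sH$ and $H^0\in\sO$ such that $TH'=H-H^0$ and the sequence $\lambda^n\theta^cH^0$
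is constant.
\end{lem}

\begin{proof}
If $H'\in\sS$ and $TH'\in\sH$, then $\sH+\sO H'$ is stable under $\sigma$. By maximality,
$H'$ lies in $\sH$ as soon as $H'-G$ is regular or zero for every $G\in\sH$.

(i) \textit{The case $d=1$.} On formal series, $T$ is bijective if $c\neq0$. If $c=0$, it
multiplies $X^j$ by $\lambda q^j-1$, which vanishes for at most one $j$. Let $H^0$ be the
corresponding term of $\hat H$ if there is one, and $0$ otherwise. Then
$\lambda^n\theta^cH^0$ is constant, and we can find a sequence $H''$ having an expansion,
such that $\eta=H-H^0-TH''$ has expansion $0$.

The equation $T\xi=\eta$ has a solution with expansion $0$. If $c\geq0$, take
\[ \xi_n=-\sum_{j\geq0}\lambda^j(\theta^c_{n+j}/\theta^c_n)\eta_{n+j}. \]
If $c<0$, define $\xi$ by $\xi_{n+1}=\lambda^{-1}q^{-cn}(\xi_n+\eta_n)$. For each $M$, we
have $|\lambda^{-1}q^{-cn}|\leq|q|^M$ for large $n$, so that $|\xi_n|/|q|^{Mn}$ is
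bounded.

Thus $H'=H''+\xi$ has an expansion and satisfies $TH'=H-H^0$. If no element of $\sH$ has
the same expansion, then all the $H'-G$ are regular, and we are done. If $G\in\sH$ has the
same expansion, then $TG-H+H^0$ is an element of $\sH$ with expansion $0$. It is therefore
zero, and we replace $H'$ by $G$.

(ii) \textit{The case $d\geq2$.} Suppose first that $H-TG$ is non-zero with $\gamma<0$ for
every $G\in\sH$, and let $H'$ be any solution of $TH'=H$. If $T\xi=\eta$ with $\eta$
regular and $\gamma(\eta)<0$, then
\[ \xi_n=\lambda^{n_0-n}\xi_{n_0}+\sum_{n_0\leq m<n}\lambda^{m-n}\eta_m. \]
The term $m=n-1$ strictly dominates for large $n$, so $\xi$ is regular. This applies to
every $\xi=H'-G$.

Otherwise, after modifying $H$ by an element of $T\sH$, we may assume that $H=0$ or
$\gamma(H)\geq0$. If $\gamma(H)=0$, then $H$ has a cluster point $\kappa$ by local
compactness, and $H-\kappa\in\sH$ is zero or has $\gamma>0$. The constant $\kappa$ lies in
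$T\sH$ if $\lambda\neq1$, and can be taken as $H^0$ if $\lambda=1$. So we may assume that
$\gamma(H)>0$.

Set $H'=-\sum_{j\geq0}\lambda^j\sigma^jH$, and let $G\in\sH$. If $G\neq0$ and
$\gamma(G)\leq0$, then $H'-G$ has eventually the same valuation as $G$. Otherwise
$H'-G=-\sum_j\lambda^j\sigma^j(H-TG)$, and this is zero or has eventually the same
valuation as $H-TG\in\sH$. In each case $H'-G$ is regular or zero.
\end{proof}

\subsection{}\label{PfStructure}\textit{Proof of Theorem \ref{Structure}.}
With the notation of Lemma \ref{Sum}, we have
\[ (\sigma-1)\Big(\binom nj\lambda^n\theta^cH'\Big)
=\binom nj\lambda^n\theta^c(H-H^0)+\binom n{j-1}\lambda^n\theta^c\cdot\lambda u^c\sigma H'. \]
Since $\lambda^n\theta^cH^0$ is constant and $(\sigma-1)\binom n{j+1}=\binom nj$, an
induction on $j$ shows that $\sE\subset(\sigma-1)\sE$. As $\sE$ contains the constants,
any $\xi\in\sS$ such that $(\sigma-1)\xi\in\sE$ lies in $\sE$.

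We now argue by induction on $r$, the case $r=0$ being clear. Let $e$ be the solution
given by Lemma \ref{Adams}, and let $\rho=\sigma e/e\in\sO^\times$. Euclidean division
gives $D=D'(\sigma-\rho)$, where $D'$ has order $r-1$ and non-zero constant term. Hence
$b=(\sigma-\rho)a$ lies in $\sE$. Multiplication by $e^{\pm1}$ and by elements of $\sO$
preserves $\sE$. Therefore $(\sigma-1)(a/e)=b/\sigma e$ lies in $\sE$, and so does
$a$.\hfill$\Box$

\section{Frobenius descent along an ultrafilter}

We next study the linear relations which exponential sequences can satisfy on an infinite
set of integers.

\subsection{}\label{Ultra}
Let $\sU$ be a non-principal ultrafilter on $\NN$, and let $L=K^\NN/\sU$ be the ultrapower
of $K$. In this section, equalities, inequalities and limits of sequences are understood
along $\sU$. In particular, a sequence with finitely many values is constant.

An element of $L^\times$ has \textit{finite rank} if it is represented by a sequence with
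values in a subgroup $\Gamma\subset K^\times$ such that $\Gamma\otimes\QQ$ is
finite-dimensional. A \textit{$p$-power sequence} is a sequence $P$ with values in
$\{1,p,p^2,\ldots\}$. The elements of finite rank form a group containing $K^\times$. This
group is stable under $z\mapsto z^P$, and under $z\mapsto z^{1/P}$ when this root exists
in $L$. A sequence of rational numbers is \textit{sparse} if it is a $\QQ$-linear
combination of $p$-power sequences. Constants are sparse, and multiplication by a
$p$-power sequence preserves sparseness.

We fix $q\in K^\times$ with $v(q)>0$, and we let $\Lambda$ be the group of elements of
$K^\times$ having a positive power in $q^\ZZ$. Thus $\Lambda=k^\times\varpi^\ZZ$ for some
$\varpi$ with $v(\varpi)>0$. A \textit{small sequence} is a sequence $w$ in $\Lambda$ such
that $v(w)\to\infty$. Evaluation at $w$ identifies $K(\{X\})$ with a subfield $F_w$ of $L$.

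A finite family in $L$ is a \textit{circuit} over a subfield $F$ if it is linearly
dependent over $F$ and no proper subfamily is. Our goal is the following statement.

\begin{thm}\label{Circuit}
Let $F$ be $K$, or $F_w$ for a small sequence $w$. Let $e_1,\ldots,e_s\in L^\times$ be
elements of finite rank which form a circuit over $F$. Then, for any homomorphism
$\varphi:K^\times\to\QQ$ such that $\varphi(q)=0$, the sequences $\varphi(e_i/e_j)$ are
sparse.
\end{thm}

It is proved in \ref{PfCircuit}, by means of the differential operators of $K$.

\subsection{}\label{Taylor}
Let $\tau=\sum_m\delta_m\eps^m:K\to K[[\eps]]$ be the homomorphism $x(t)\mapsto
x(t(1+\eps))$. Thus $\delta_m(t^i)=\binom imt^i$, and $v(\delta_mx)\geq v(x)$. An element
$x$ is a $p^r$-th power if and only if $\delta_mx=0$ for $0<m<p^r$. Applying the
$\delta_m$ termwise, we obtain a homomorphism $\tau:L\to L[[\eps]]$. We call $x\in L$
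\textit{horizontal} if $\tau x=x$, that is, if $x$ is a $p^r$-th power in $L$ for every
$r$. The horizontal elements of $K$ are those of $k$. Since $1+\eps L[[\eps]]$ is torsion
free, an element having a horizontal positive power is horizontal.

We call $e\neq0$ an \textit{eigenvector} if $\chi_e=\tau e/e$ belongs to $K[[\eps]]$.
\textit{Every element of finite rank is an eigenvector.} Indeed, if $e$ takes its values
in a group $\Gamma$ of finite rank, then $\Gamma/\Gamma^{p^r}$ is finite. So, for each
$r$, we can write $e=\kappa_re_r^{p^r}$ with $\kappa_r\in K^\times$, and then
$\chi_e\equiv\tau\kappa_r/\kappa_r\bmod\eps^{p^r}$.

Let $z_1,\ldots,z_s\in L^\times$, not all in $k$. For almost all $n$, there is a largest
power $P_n$ of $|k|$ such that all the $z_{j,n}$ are $P_n$-th powers in $K$. We call
$(z_j^{1/P})$ the \textit{maximal root} of the family. Its members are not all horizontal.

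Finally, if $w$ is a small sequence, we define $\tau$ on $K((X))$ by
\[ \tau\Big(\sum h_jX^j\Big)=\sum\tau(h_j)\chi_w^jX^j. \]
The coefficients of $\chi_w^{\pm1}$ are integral, so the $\delta_m$ preserve $K(\{X\})$.
By continuity, they agree there with the operators induced by $L$ on $F_w$.

\begin{lem}\label{Minimal}
Let $L'\supset K$ be a field, endowed with a homomorphism
$\tau=\sum\delta_m\eps^m:L'\to L'[[\eps]]$ which extends that of $K$ and satisfies
$\delta_0=\mathrm{Id}$. Let $F\supset K$ be a subfield and $N\subset L'$ an $F$-subspace,
both stable under the $\delta_m$. Let $e_1,\ldots,e_s$ be eigenvectors, and
\[ W=\Big\{(f_j)\in F^s : \sum f_je_j\in N\Big\}. \]
If $(f_j)$ is a non-zero vector of $W$ with minimal support, then the quotient of any two
non-zero terms $f_je_j$ is horizontal.
\end{lem}

\begin{proof}
We may assume that $f_1=1$. Let $x=\sum f_je_j$. The series
\[ \chi_{e_1}^{-1}\tau(x)=\sum_j\tau(f_j)\chi_{e_j}\chi_{e_1}^{-1}e_j \]
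has its coefficients in $N$. So, for $m>0$, the coefficient of $\eps^m$ in
$(\tau(f_j)\chi_{e_j}\chi_{e_1}^{-1})_j$ is a vector of $W$. Its support lies in that of
$(f_j)$ and does not contain $1$, hence it is zero. This means that $f_je_j/e_1$ is
horizontal for all $j$.
\end{proof}

We shall use freely that a subspace of $F^s$ is spanned by its vectors of minimal support,
and that it is a line if one of these vectors has full support.

\begin{lem}\label{Series}
Let $w$ be a small sequence. There is a monomial $Y=\kappa X^m$, with $m>0$ and
$\kappa\in\Lambda$, such that every eigenvector $f\in K((X))$ has the form
\[ f=hX^jG(Y),\qquad h\in K^\times,\quad G\in1+Xk[[X]]. \]
In particular, $f$ converges. Moreover, the quotient of $f$ by any of its non-zero
monomials is horizontal.
\end{lem}

\begin{proof}
Comparing the coefficients of $X^i$ in $\tau f=\chi_ff$ gives the last assertion. So the
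quotients of the monomials of $f$ lie in the group of horizontal monomials. The degree
maps this group to $\ZZ$ with kernel $k^\times$. If the image is zero, then $f$ is a
monomial, and we take $Y=X$. Otherwise the group is generated by $k^\times$ and a monomial
$Y=\kappa X^m$ with $m>0$, and $f$ has the required form.

It remains to see that $\kappa\in\Lambda$. As $y=\kappa w^m$ is horizontal, $v(y)$ is
divisible by every $p^r$, so $\varpi^{v(y)}$ is horizontal. Hence so is
$y^{v(\varpi)}\varpi^{-v(y)}$. Up to a factor in $k^\times$, this is the constant
$\kappa^{v(\varpi)}\varpi^{-v(\kappa)}$, which must therefore lie in $k^\times$.
\end{proof}

\subsection{}\label{PfCircuit}\textit{Proof of Theorem \ref{Circuit}.}
We use induction on $s$; there is no circuit when $s=1$. Note that $\varphi$ vanishes on
$\Lambda$. Call a relation \textit{non-degenerate} if no proper non-empty subsum vanishes.

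(i) Suppose that $s$ elements $z_j$ of finite rank satisfy a non-degenerate relation $\sum
f_jz_j=0$ over a field of the type allowed for $F$, and do not form a circuit over this
field. The relation is a sum of relations supported on circuits with fewer than $s$
members. Join two indices when they lie in such a circuit. The subsum over each connected
component vanishes, so there is only one component. By the induction hypothesis, all the
$\varphi(z_i/z_j)$ are sparse.

(ii) Suppose that $z_1=1,z_2,\ldots,z_s$ have finite rank and that $\sum z_j=0$ is a
non-degenerate relation. We claim that the $\varphi(z_j)$ are sparse. This is clear if all
the $z_j$ lie in $k$. Otherwise, the maximal root satisfies the non-degenerate relation
$\sum z_j^{1/P}=0$. Its members are not all horizontal, and the first one is $1$. By Lemma
\ref{Minimal} with $N=0$, they do not form a circuit over $K$. By (i), the
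$\varphi(z_j)=P\varphi(z_j^{1/P})$ are sparse.

(iii) Now let $\sum f_je_j=0$ be the relation of the given circuit. We may assume that
$e_1=f_1=1$. If $F=K$, we apply (ii) to the $f_je_j$. If $F=F_w$, the $f_je_j$ are
horizontal by Lemma \ref{Minimal}, so the $f_j$ are eigenvectors. Lemma \ref{Series} gives
\[ f_je_j=z_jG_j(y),\qquad z_j\in K^\times w^\ZZ e_j,\quad G_j\in1+Xk[[X]], \]
where $y$ is a small sequence, and $z_1=G_1=1$. Since $\varphi(z_j/e_j)$ is constant, it
suffices to show that the $\varphi(z_j)$ are sparse. If all the $G_j$ are equal to $1$,
this follows from (ii). Otherwise, let $(z'_1,\ldots,z'_s,y')$ be the maximal root of
$(z_1,\ldots,z_s,y)$, with exponent $P$. As the $P_n$ are powers of $|k|$, we have
$G_j(y)=G_j(y')^P$.

If $v(y')$ is bounded, then $y'$ is constant, because it takes its values in $\Lambda$.
The $z_jG_j(y')^P$ then have finite rank, and (ii) shows that the
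$\varphi(z_j)+P\varphi(G_j(y'))$ are sparse. Hence so are the $\varphi(z_j)$.

If $v(y')\to\infty$, then $y'$ is a small sequence, and $\sum G_j(y')z'_j=0$ is a
non-degenerate relation over $F_{y'}$. Suppose that the $z'_j$ form a circuit over
$F_{y'}$. By Lemmas \ref{Minimal} and \ref{Series}, $z'_jy'^i$ is horizontal whenever
$X^i$ occurs in $G_j$. Then all the $z'_j$ and some positive power of $y'$ are horizontal,
which is impossible for a maximal root. So (i) applies, and the
$\varphi(z_j)=P\varphi(z'_j)$ are sparse.\hfill$\Box$

\medskip
The same descent controls the valuation of a sum which does not vanish.

\begin{prop}\label{Valuation}
Let $e_1,\ldots,e_s$ have finite rank, and suppose that $x=\sum e_j\neq0$. Then $v(x)$ is
the sum of a sparse sequence and a $\ZZ$-linear combination of the $v(e_j)$.
\end{prop}

\begin{proof}
We use induction on $s$. We may assume that $e_1=1$, and that the $e_j$ are not all in
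$k$. Passing to the maximal root, we may assume that they are not all horizontal. Apply
Lemma \ref{Minimal} with $F=K$ and
\[ N=\{y\in L : v(y)\geq v(x)-M\text{ for some }M\in\NN\}. \]
The vector $(1,\ldots,1)$ lies in $W$, and its support is not minimal. So $x$ is a finite
sum of elements $y=\sum f_je_j\in N$, each having fewer than $s$ terms. For one of them
$v(y)\leq v(x)$. Then $v(x)-v(y)$ is constant, and the induction hypothesis applies to $y$.
\end{proof}

The last result of this section removes divergent series from a relation.

\begin{prop}\label{Disjoint}
Let $u=(q^n)$ and $F=F_u$. Let $H_1,\ldots,H_m$ be sequences in $K$ having expansions in
$K((X))$, in the sense of \ref{Setup}, which are linearly independent over $K(\{X\})$. Let
$b_1,\ldots,b_m$ be $F$-linear combinations of elements of finite rank. If $\sum
H_jb_j=0$ in $L$, then all the $b_j$ are zero in $L$.
\end{prop}

\begin{proof}
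Let $\sB$ (resp.\ $\sI$) be the set of $x\in L$ such that $v(x)\geq Mn$ for some (resp.\
for every) $M\in\ZZ$. Then $\sB$ is a valuation ring containing $F$, with maximal ideal
$\sI$. The $\delta_m$ do not decrease $v$, so they act on the field $L'=\sB/\sI$. Sending
a series to the class of a sequence having this expansion embeds $K((X))$ in $L'$. By
truncation, this embedding commutes with the $\delta_m$.

Let $V$ be a finite-dimensional $F$-space which contains the $b_j$ and is spanned by
eigenvectors. The subspaces $V\cap x\sB$, for $x\in V$, form a finite chain and are stable
under the $\delta_m$. By Lemma \ref{Minimal}, each of them is spanned by eigenvectors.
Choose a basis $(e_i)$ of $V$ made of eigenvectors and containing a basis of each member
of the chain. If some $b_j$ is non-zero, the relation becomes $\sum H'_ie_i=0$, where the
$H'_i$ are $F$-linear combinations of the $H_j$, not all trivial. Each non-trivial one has
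a non-zero image in $K((X))$.

Among the $i$ such that $H'_i\neq0$, let $J$ be the set of those for which $e_i\sB$ is
largest, and let $i_0\in J$. The images in $L'$ of the $e_i/e_{i_0}$, $i\in J$, are
eigenvectors. They are linearly independent over $F$, by the choice of the basis, and
linearly dependent over $K((X))$. Take a relation over $K((X))$ with minimal support and
with one coefficient equal to $1$. By Lemma \ref{Minimal}, its non-zero coefficients are
eigenvectors. By Lemma \ref{Series}, they lie in $F$. This is a contradiction.
\end{proof}

\section{Zero sets and return sets}

We first treat equations over a local field, and then reduce the general case to this one.

\begin{thm}\label{Local}
Under the hypotheses of \ref{Setup}, assume that $d\notin\{p,p^2,\ldots\}$. Consider
finitely many sequences in $K$, each annihilated in $\sS$ by a non-zero operator of
$\sO[\sigma]$. Then the set $S$ of their common zeros is $p$-normal.
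\end{thm}

The proof occupies \ref{PfOne} and \ref{PfTwo}. We need one more lemma. Given an
ultrafilter $\sU$, any sparse sequence can be written
\begin{equation}\label{normal}
c_0+c_1P_1+\cdots+c_lP_l,\qquad c_1,\ldots,c_l\neq0,\quad P_i/P_{i-1}\to\infty,
\end{equation}
where the $P_i$ are $p$-power sequences and $P_0=1$. To see this, group together the
$p$-power sequences whose quotient is constant.

\begin{lem}\label{Spread}
Suppose that the sequence $n$ is sparse along $\sU$. Let $\Delta\subset1+tk[[t]]$ be a
finite set, and let $0<|q|<1$. There is a $p$-set $Z\in\sU$ such that every sequence
\[ b_n=\sum_{\lambda\in\Delta}f_\lambda(q^n)\lambda^n,\qquad f_\lambda\in K(\{X\}), \]
either vanishes for all large $n\in Z$, or is non-zero and satisfies $v(b_n)=O(n)$ along
$\sU$.
\end{lem}

\begin{proof}
Write $n$ in the form \eqref{normal}. Then $l\geq1$, $c_l>0$ and $n\sim c_lP_l$. Let
$e\geq1$ be such that the $r_i=ec_i$ are integers. Enlarge $K$ so that it contains $e$-th
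roots $\tilde q$ of $q$ and $\tilde\lambda$ of each $\lambda$, and let $k$, $t$ and $v$
refer to the new field. After moving constant powers of $p$ from the $P_i$ to the $c_i$,
we may assume that the $P_i$ are powers of $|k|$. Let $Z'\in\sU$ be the set of $n\in\NN$
of the form $c_0+\sum c_iQ_i$, where the $Q_i$ are arbitrary powers of $|k|$. It is a
finite union of $p$-sets, and we take for $Z$ one of them which belongs to $\sU$.

Write $f_\lambda=\sum_jh_{\lambda,j}X^j$ and $w_{\lambda,j}=\tilde q^j\tilde\lambda$. For
$n=c_0+\sum c_iQ_i\in Z'$, we have
\[ (q^j\lambda)^n=w_{\lambda,j}^{r_0}\prod_{i=1}^l(w_{\lambda,j}^{r_i})^{Q_i}. \]
Raising an element of $K$ to the power $Q_i$ amounts to substituting $t^{Q_i}$ for $t$.
Denote by $[x]_\alpha\in k$ the coefficient of $t^\alpha$ in $x$. Then, for large $n\in Z'$,
\begin{equation}\label{expand}
b_n=\sum_{\alpha\in\ZZ^l}\Psi_\alpha t^{\alpha_1Q_1+\cdots+\alpha_lQ_l},\qquad
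\Psi_\alpha=\sum_{\lambda,j}h_{\lambda,j}w_{\lambda,j}^{r_0}
\prod_{i=1}^l[w_{\lambda,j}^{r_i}]_{\alpha_i}.
\end{equation}
The sum defining $\Psi_\alpha$ is finite, since $r_l>0$. The rearrangement is legitimate
as soon as the $f_\lambda$ converge at $q^n$, because the family of all terms then tends
to $0$. The $\Psi_\alpha$ do not depend on the $Q_i$. If they are all zero, the first
alternative holds.

Suppose that $\Psi_\alpha\neq0$, and take $Q_i=P_i$. Choose $J$ so large that the terms
with $j>J$ do not contribute to $\Psi_\alpha$, and that their sum in $b_n$ has valuation
$>(\alpha_l+1)P_l$ along $\sU$. This is possible since $n\sim c_lP_l$, and since
$v(h_{\lambda,j})\geq-Cj$ for $j\geq1$ and some constant $C$. The sum $b'_n$ of the terms
with $j\leq J$ has an expansion of the form \eqref{expand}. Its coefficients are bounded,
and its support contains $\alpha$ and is bounded below in each coordinate. Let $\alpha'$
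be the least element of this support for the lexicographic order in which the last
coordinate is compared first. As $P_i/P_{i-1}\to\infty$, the term of index $\alpha'$
strictly dominates the others. Thus
\[ v(b'_n)=\sum\alpha'_iP_i+O(1)<(\alpha_l+1)P_l, \]
and $v(b_n)=v(b'_n)=O(n)$.
\end{proof}

\subsection{}\label{PfOne}\textit{Proof of Theorem \ref{Local}: reduction, and the case
$d=1$.} Shifting all the sequences by the same amount, we may assume that the operators
have non-zero constant terms. By Theorem \ref{Structure}, the sequences lie in $\sE$. It
suffices to prove the following assertion:
\begin{itemize}
\item[$(*)$] Every non-principal ultrafilter $\sU$ containing $S$ contains an elementary
set $Z$ such that $Z\setminus S$ is finite.
\end{itemize}
Indeed, if no finite union of elementary sets $Z$ with $Z\setminus S$ finite covers $S$ up
to a finite set, then $S$ and the complements of these sets lie in a common non-principal
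ultrafilter, which contradicts $(*)$.

Fix $\sU$, and assume that $d=1$. Write the given sequences as sums of terms
\eqref{terms}, and choose an $\sO$-basis $H_1,\ldots,H_m$ of the span of the elements of
$\sH$ which occur. As non-zero elements of $\sH$ are regular, the expansions of the $H_j$
are linearly independent over $\sO$. Enlarge $K$ and replace $q$ and $u$ by roots, so that
all the data are defined over $K$, all exponents are integers, and each $\lambda$ lies in
$q^\ZZ k^\times(1+tk[[t]])$. The binomial coefficients and the powers of elements of
$k^\times$ are periodic in $n$. Hence there is an infinite progression $A\in\sU$ such
that, for large $n\in A$, each of the given sequences has the form
\[ a=\sum_jH_jb_j,\qquad b_j=\sum_{c,\lambda}f_{j,c,\lambda}(u)\,\theta^c\lambda^n. \]
Here $f_{j,c,\lambda}\in K(\{X\})$, $c$ runs over a finite set of integers, and $\lambda$
runs over a finite set $\Delta\subset1+tk[[t]]$. The $\theta^c\lambda^n$ have finite rank,
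and $a=0$ in $L$. By Proposition \ref{Disjoint}, each $b_j$ is zero in $L$.

(i) \textit{The sequence $n$ is not sparse along $\sU$.} We claim that the
$\theta^c\lambda^n$ are linearly independent over $F_u$. Otherwise, some of them form a
circuit. Its members cannot all have the same $\lambda$, because $v(\theta)$ grows like
$n^2$, while non-zero elements of $F_u$ have valuation $O(n)$. So two values
$\lambda\neq\lambda'$ occur. The unit $\lambda/\lambda'$ is not a root of unity, hence is
multiplicatively independent of $q$. Choose $\varphi:K^\times\to\QQ$ such that
$\varphi(q)=0$ and $\varphi(\lambda/\lambda')=1$. Theorem \ref{Circuit} shows that $n$ is
sparse, a contradiction. Thus all the $f_{j,c,\lambda}$ are zero, and $(*)$ holds with
$Z=A$.

(ii) \textit{The sequence $n$ is sparse along $\sU$.} Let $Z$ be the $p$-set given by
Lemma \ref{Spread}. Write $b_j=\sum_c\theta^cb_{j,c}$, where $b_{j,c}=\sum_\lambda
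f_{j,c,\lambda}(u)\lambda^n$. If some $b_{j,c}$ did not vanish for large $n\in Z$, the
term with the least such $c$ would strictly dominate along $\sU$, and $b_j$ would be
non-zero in $L$. Hence the given sequences vanish for large $n\in Z\cap A$. This set is a
finite union of $p$-sets, and one of them belongs to $\sU$. This proves $(*)$ when $d=1$.

\subsection{}\label{PfTwo}\textit{Proof of Theorem \ref{Local}: the case $d\geq2$.}
We use the following results of Evertse and van der Poorten--Schlickewei \cite[Th.~1 and
2]{Ev}. Fix $r$ and a finite set of primes, and let $y_1,\ldots,y_r$ be non-zero integers
whose prime factors lie in this set.
\begin{itemize}
\item[(a)] If $\sum y_i=0$ and no proper non-empty subsum vanishes, there are only
finitely many possibilities for the quotients $y_i/y_j$.
\item[(b)] If no non-empty subsum vanishes, then $|\sum y_i|\geq C\max|y_i|^{1/2}$, for
the usual absolute value and a constant $C>0$ independent of the $y_i$.
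\end{itemize}

They imply that, for rational numbers $\gamma\neq0$ and $\beta$, \textit{the sequence
$\gamma d^n-\beta n$ is not sparse along $\sU$}. Indeed, suppose that it has the form
\eqref{normal}. After clearing denominators, consider the terms $\gamma d^n$ and
$-c_iP_i$, omitting $c_0$ if it is zero. Their sum is $O(n)$, so by (b) some subsum
vanishes along $\sU$. A minimal one contains $\gamma d^n$, since $P_i/P_{i-1}\to\infty$.
By (a), some quotient $d^n/P_i$ is constant along $\sU$. Then $d$ is a power of $p$,
contrary to the hypothesis.

Now write the given sequences as sums of terms \eqref{terms}, and enlarge $K$ so that it
contains the $\lambda$ and the values of the elements of $\sH$ which occur. These elements
span a finite-dimensional $K$-space, which has a basis $H_1,\ldots,H_m$ with distinct
$\gamma(H_j)$. For if $\gamma(H)=\gamma(H')$, then $H/H'$ has a cluster point $\kappa\in
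K$, and $H-\kappa H'$ is zero or has a larger $\gamma$. For large $n$ in some progression
$A\in\sU$, each of the given sequences therefore has the form
\[ a=\sum_jH_jb_j,\qquad b_{j,n}=\sum_\lambda\kappa_{j,\lambda}\lambda^n,\quad
\kappa_{j,\lambda}\in K. \]

If the $b_j$ are not all zero in $L$, two non-zero terms $H_ib_i$ and $H_jb_j$ have the
same valuation, since $a=0$ in $L$. By Proposition \ref{Valuation},
$(\gamma(H_i)-\gamma(H_j))d^n$ is then the sum of a sparse sequence and a multiple of $n$.
We have just seen that this is impossible. So the set of common zeros of all the $b_j$
belongs to $\sU$. The $b_j$ satisfy recurrences with constant coefficients, and the case
$d=1$ of $(*)$ applies to them, with $q=t$. It gives an elementary set $Z\in\sU$ on which
they eventually vanish. Then $Z\cap A$ is a finite union of elementary sets, one of which
satisfies $(*)$.\hfill$\Box$

\begin{thm}\label{Main}
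Let $\Omega$ be a field of characteristic $p$. Let $g\in\Omega(x)$ be either an
automorphism of $\PP^1$, or a polynomial of degree $d\geq2$ which is not a power of $p$.
Let $x_0\in\PP^1(\Omega)$ have an infinite orbit $x_n=g^n(x_0)$. Consider finitely many
sequences in $\Omega$, each satisfying for large $n$ a recurrence
\[ A_0(x_n)a_n+\cdots+A_r(x_n)a_{n+r}=0, \]
where the $A_i\in\Omega(x)$ are not all zero. Then the set of their common zeros is
$p$-normal.
\end{thm}

\begin{proof}
The $x_n$ are distinct, so a non-zero rational function is defined and non-zero at $x_n$
for large $n$. Hence the sequences take their values in a finitely generated field, and we
may assume that $\Omega$ is finitely generated. It suffices to embed $\Omega$ in a local
field and to find a coordinate $u$ on $\PP^1$ for which the hypotheses of \ref{Setup}
hold. The $A_i(x_n)$ then lie in $\sO$, and Theorem \ref{Local} applies. We shall use that
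$t\FF_p[[t]]$ contains infinitely many algebraically independent elements.

Suppose that $g$ is an automorphism. It has infinite order, so it is not unipotent. After
a finite extension of $\Omega$, there is a coordinate $u$ in which $g(u)=qu$ and
$u_n=q^n$. Since $q$ is not a root of unity, it belongs to a transcendence basis of
$\Omega$ over $\FF_p$. Send this basis to algebraically independent elements of
$t\FF_p[[t]]$, and extend the resulting embedding to an embedding of $\Omega$ in a finite
extension of $\FF_p((t))$. Then $0<|q|<1$.

Suppose that $g=\sum_{i\leq d}g_ix^i$ is a polynomial of degree $d\geq2$. Let $Y$ be a
normal projective variety over $\FF_p$ with function field $\Omega$. The poles of the
$x_n$ lie among those of $x_0$ and of the $g_i$. The $x_n$ cannot all belong to one of the
finite sets $H^0(Y,\sO_Y(E))$, where $E$ is a divisor. So their pole order is unbounded
along some prime divisor. For a suitable $m$, the functions
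\[ 1/x_m,\qquad 1/(g_dx_m^{d-1}),\qquad g_i/(g_dx_m^{d-i})\quad(i<d) \]
all vanish along this divisor. Choose a closed point $y$ on it at which $Y$ is smooth and
these functions are regular. Then $\widehat{\sO}_{Y,y}=k[[s_1,\ldots,s_r]]$, where the
$s_i\in\sO_{Y,y}$ form a transcendence basis of $\Omega$. Send the $s_i$ to algebraically
independent elements of $tk[[t]]$. The resulting local homomorphism $\sO_{Y,y}\to k[[t]]$
is injective, since its image has transcendence degree $r$. For this embedding, the above
functions have absolute value $<1$, whence $|x_n|\to\infty$. We take $u=1/x$, in which $g$
becomes the convergent series $1/g(1/u)$, of order $d$.
\end{proof}

\begin{thm}\label{DML}
Let $\Omega$ and $g$ be as in Theorem \ref{Main}, and let $f$ be the rational self-map
\[ f(x,y)=(g(x),A(x)y+h(x)),\qquad A\in M_N(\Omega(x)),\quad h\in\Omega(x)^N, \]
of $\PP^1\times\Af^N$. Let $z=(x_0,y_0)$ be an $\Omega$-point such that $A$ and $h$ are
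regular on the orbit of $x_0$, and let $V$ be a closed subvariety. Then
$\{n\in\NN : f^n(z)\in V\}$ is $p$-normal.
\end{thm}

\begin{proof}
Write $f^n(z)=(x_n,y_n)$, and suppose first that the orbit of $x_0$ is infinite. For large
$n$, the condition $f^n(z)\in V$ is the vanishing at $(x_n,y_n)$ of finitely many
polynomials $R\in\Omega[x,y]$. The $R\circ f^i$ have bounded degree in $y$, so they
satisfy a non-trivial relation $\sum A_i(x)\,R\circ f^i=0$ over $\Omega(x)$. Evaluating it
at $(x_n,y_n)$, we see that Theorem \ref{Main} applies to the sequences $R(x_n,y_n)$.

If the orbit of $x_0$ is finite, then, up to a finite set, $\NN$ is a union of
progressions on each of which $x_n$ is constant and $y_n$ is an orbit of an affine map. On
each of them, the equations of the fibre of $V$ give sequences satisfying recurrences with
constant coefficients. We conclude by Derksen's theorem, or by Theorem \ref{Main} applied
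over $\Omega(q)$, with $q$ an indeterminate.
\end{proof}

\begin{rmks}
(i) The condition on $d$ is used only in \ref{PfTwo}. If $d$ is a power of $p$, the
valuation of an exponential sum could a priori be of the same size as $v(u_n)$ for
infinitely many $n$, and our argument does not separate the two. We do not know whether
Theorem \ref{Main} holds in that case.

(ii) For an arbitrary rational function $g$, Theorem \ref{Local} still gives the
conclusions of Theorems \ref{Main} and \ref{DML} whenever the data can be embedded in a
local field in which the orbit tends to a fixed point of local degree $d\geq2$, with $d$
not a power of $p$.

(iii) Unlike Derksen's, our proof gives no procedure for computing the progressions and
the $p$-sets.
\end{rmks}

\end{document}
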